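\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\G{\Gamma}
\def\F{\mathrm{F}}
\def\CL{\mathrm{CL}}
\def\CAT{\mathrm{CAT}}
\def\Hom{\mathrm{Hom}}
\def\<{\langle}
\def\>{\rangle}
\def\ssm{\smallsetminus}

\begin{document}

\title[Type F subgroups with unsolvable conjugacy problem]{Type F subgroups of hyperbolic groups \\ with unsolvable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free hyperbolic group with a subgroup that has a finite classifying space and an unsolvable conjugacy problem. No recursive function bounds the conjugator length function of this subgroup. We also exhibit a hyperbolic group for which the isomorphism problem is unsolvable among the subgroups that have finite classifying spaces.

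\smallskip
\noindent\textbf{2020 Mathematics Subject Classification: 20F67, 20F10, 20F65}

\noindent\emph{Key words and phrases:} conjugacy problem, conjugator length, hyperbolic group, finiteness properties
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the conjugacy problem in subgroups of hyperbolic groups. Our aim is to show that even the strongest of the standard finiteness properties does not make it solvable. A group is of \emph{type $\F$} if it has a finite classifying space. It is of \emph{type $\F_n$} if it has one with finite $n$-skeleton, and of \emph{type $\F_\infty$} if this holds for all $n$. For a finitely generated group $A$, the \emph{conjugator length} $\CL_A(n)$ is the least integer such that any two conjugate elements of total length at most $n$ have a conjugator of at most that length. If $A$ has solvable word problem, then its conjugacy problem is solvable exactly when $\CL_A$ has a recursive upper bound; see \cite{BRS}.

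Hyperbolic groups have linear conjugator length, but the Rips construction \cite{Rips} gives them finitely generated subgroups with unsolvable conjugacy problem. Those subgroups are not finitely presented. Fibre products turn them into finitely presented examples inside products of two hyperbolic groups \cite{BBMS} and inside right-angled Artin groups \cite{Bridson}. Bridson and Riley \cite{BR} recently used fibre products and central extensions to produce fast-growing conjugator length functions.

Inside a single hyperbolic group, finiteness properties are far more restrictive. Brady \cite{Brady} found a finitely presented subgroup that is not hyperbolic, and Llosa Isenrich and Py \cite{LP} found subgroups of type $\F_n$ but not $\F_{n+1}$ for every $n$. For a long time it seemed possible that all subgroups of type $\F$ are hyperbolic \cite[Question~1.1]{Bestvina}. Italiano, Martelli and Migliorini \cite{IMM} disproved this by fibring a hyperbolic $5$-manifold over the circle. Their examples, however, are kernels of maps to $\Z$, and such kernels have solvable conjugacy problem. That leaves open the algorithmic content of the question: does a subgroup of type $\F$ inherit a solution to the conjugacy problem? We show that it need not.

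\begin{theorem}\label{t:main}
There is a torsion-free hyperbolic group $\G$ with a subgroup $H$ of type $\F$ whose conjugacy problem is unsolvable. In particular, $\CL_H$ has no recursive upper bound.
\end{theorem}

Groves and Wilton \cite[Section~7]{GW} raise the isomorphism problem for finitely presented subgroups of a hyperbolic group. Type $\F$ does not help there either.

\begin{theorem}\label{t:iso}
There is a torsion-free hyperbolic group $\G^+$ for which no algorithm, given finite presentations of two subgroups of type $\F$, decides whether they are isomorphic.
\end{theorem}

We now outline the construction and identify the ideas that it borrows.

\subsection*{From orbits to conjugacy}
Both constructions in \cite{BR} follow one plan. One chooses pairs of elements whose conjugators in a tame group can be listed, and arranges that conjugacy in the group of interest is a side condition on that list. For central extensions the condition concerns an integer, which an automorphism stretches. For fibre products it is membership of a subgroup.

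Our side condition is of the second kind. The tame group is $\G$, the list is a coset of a cyclic group, and membership of $H$ is governed by an integer that is stretched by different factors on different residue classes. Specifically, in Section~\ref{s:perm} we give a permutation $f$ of $\Z$ that is affine on residue classes and has a non-recursive orbit. We then build a hyperbolic group $G$ that acts on $\Z$ with stabilisers of type $\F$, so that a free-by-cyclic retract $C<G$ acts through $\<f\>$. The group $\G$ is the double of $G$ along $C$, and $H$ is generated by the two copies of a stabiliser.

The arithmetic encoding of machines goes back to Conway \cite{Conway}. Kazachkov \cite{Kaz} recently used such an encoding, and a similar passage from double cosets to membership, to find free subgroups of right-angled Artin groups with unsolvable membership problem.

\subsection*{Stabilisers of type $\F$}
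The main difficulty is to control the stabilisers. In Section~\ref{s:square} we find, in one of the groups $V$ of \cite{IMM}, four $3$-manifold subgroups that meet like the sides of a square. Using a theorem of Agol \cite{Agol}, we arrange that a single cohomology class fibres $V$ and all four sides. In Section~\ref{s:retract} we split this class into four summands, one for each corner. The compatible retractions used for this are in the spirit of \cite{HW, Shepherd}.

In Section~\ref{s:G} we form $G$ by placing a copy of $V$ on each square of a complex with fundamental group $C$, in the manner of hyperbolization \cite{DJ}. In Section~\ref{s:action} we weight the four summands so that the scale of the class drifts slowly across the complex. Fibring is an open condition, so each copy of $V$ still has stabilisers of type $\F$, while the accumulated drift realises the slopes of $f$. Sections~\ref{s:conj} and~\ref{s:iso} complete the proofs.

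\section{Preliminaries}

\subsection*{Hyperbolic groups}
Our general reference is \cite{BH}. In a torsion-free hyperbolic group, centralisers of non-trivial elements are cyclic, and maximal cyclic subgroups are malnormal and quasiconvex. An amalgam of two hyperbolic groups along a subgroup that is malnormal and quasiconvex in both is hyperbolic \cite{BF, KM}.

\begin{lemma}\label{l:retract}
A retract $R$ of a torsion-free hyperbolic group is quasiconvex and malnormal.
\end{lemma}

\begin{proof}
Retracts are undistorted, hence quasiconvex. Let $r$ be the retraction, and suppose that $x\in R\ssm\{1\}$ and $gxg^{-1}\in R$. Then $k=r(g)^{-1}g$ commutes with $x$, so $k^a=x^b$ for some $a\neq0$ and some $b$. Applying $r$ gives $x^b=1$. Thus $k=1$ and $g\in R$.
\end{proof}

\begin{thm}[Gitik \cite{Gitik}; Mart\'{\i}nez-Pedroza--Sisto \cite{MPS}]\label{t:amalgam}
Let $A$ and $B$ be quasiconvex subgroups of a hyperbolic group, and let $J=A\cap B$. There is a constant $\ell$ with the following property. If $A_1\le A$ and $B_1\le B$ are quasiconvex, contain $J$, and contain no element outside $J$ of length less than $\ell$, then $\<A_1,B_1\>$ is quasiconvex and is naturally isomorphic to $A_1\ast_JB_1$.
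\end{thm}

\subsection*{Special groups}
By a \emph{special} group we mean the fundamental group of a compact special cube complex. Such groups are torsion-free, and their finite-index subgroups are special. Every quasiconvex subgroup $U$ of a special hyperbolic group is a retract of a finite-index subgroup and is separable \cite{HW}. In particular, any finite set disjoint from $U$ is disjoint from some finite-index subgroup containing $U$.

\subsection*{Finiteness properties}
We use two standard facts.
\begin{enumerate}
\item[(F1)] A group that acts on a contractible complex, with finitely many orbits of cells and with cell stabilisers of type $\F_\infty$, is of type $\F_\infty$ \cite{Brown}.
\item[(F2)] A subgroup $A$ of type $\F_\infty$ in a torsion-free hyperbolic group is of type $\F$. Indeed, $A$ has finite cohomological dimension, so its classifying space is finitely dominated. Wall's finiteness obstruction \cite{Wall} lies in $\widetilde K_0(\Z A)$, which vanishes for torsion-free subgroups of hyperbolic groups \cite{BLR}.
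\end{enumerate}

\subsection*{Fibred classes}
Let $A$ be a torsion-free hyperbolic group. We call $\chi\in\Hom(A,\Q)$ \emph{fibred} if $\chi\neq0$ and $\ker\chi$ is of type $\F_\infty$. For $A\cong\Z$ this just means that $\chi\neq 0$.

\begin{lemma}\label{l:open}
The fibred classes form an open subset of $\Hom(A,\Q)$. If $A_1$ has finite index in $A$, then $\chi$ is fibred if and only if $\chi|_{A_1}$ is fibred.
\end{lemma}

\begin{proof}
Let $k\ge2$ be at least the cohomological dimension of $A$. A subgroup of type $\F_k$ is then of type $\F_\infty$. For $\chi\neq0$, the kernel is of type $\F_k$ if and only if $\pm\chi$ lie in the invariant $\Sigma^k(A)$, which is open \cite{BiRe, Renz}. The second assertion holds because type $\F_\infty$ is a commensurability invariant.
\end{proof}

\section{A permutation with a non-recursive orbit}\label{s:perm}

A \emph{counter machine} has finitely many states and finitely many counters with values in $\N$. Each instruction has a source state and a target state. It either changes one counter by $1$, $0$ or $-1$, or it tests that one counter is zero, or it tests that one counter is positive. We call the machine \emph{reversible} if two instructions share a source, or share a target, only when they are the two tests of one counter. Running a reversible machine backwards gives another.

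Morita \cite[Section~3]{Morita}, following Bennett \cite{Bennett}, showed that for each partial recursive function $\varphi$ there is a reversible machine that transforms $(x,0,0,\dots,0)$ into $(x,\varphi(x),0,\dots,0)$ whenever $\varphi(x)$ is defined. No instruction enters its initial state or leaves its final state.

\begin{prop}\label{p:perm}
There are integers $d\ge1$ and $n_0$ and a permutation $f$ of $\Z$ such that $f$ is affine with positive slope on each residue class modulo $d$, and the orbit $\mathcal O=\{f^j(n_0)\mid j\in\Z\}$ is not recursive.
\end{prop}

\begin{proof}
Let $e:\Z\to\N$ be a computable injection with non-recursive image. The partial function $h:e(j)\mapsto e(j+1)$ and its inverse are partial recursive. Morita's machines for $h$, $h^{-1}$ and the identity, run forwards or backwards, carry out the four steps
$$(x,0)\mapsto(x,h(x))\mapsto(0,h(x))\mapsto(h(x),h(x))\mapsto(h(x),0),$$
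where the counters not shown are zero. Chain these four machines cyclically, identifying the final state of each with the initial state of the next. The result is reversible. Let $q_0$ be the initial state of the first machine. The run through $(q_0;e(0),0,\dots,0)$ is bi-infinite, and it contains $(q_0;x,0,\dots,0)$ if and only if $x\in e(\Z)$.

Let $\Omega$ consist of one copy of $\Z$ for each state. Encode $(q;c_1,\dots,c_k)$ as $p_1^{c_1}\cdots p_k^{c_k}$ in the copy for $q$, where the $p_i$ are distinct primes. An instruction then becomes multiplication by $p_i$, $1$ or $p_i^{-1}$, defined on a union of residue classes modulo $p_i$. By reversibility these maps combine to a partial injection $g$ of $\Omega$, whose domain and image are finite unions of residue classes. Define a permutation of $\Omega\times\{\pm\}$ by
$$f(\omega,+)=\begin{cases}(g\omega,+)&\text{if $g\omega$ is defined,}\\(\omega,-)&\text{otherwise,}\end{cases}
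\qquad
f(\omega,-)=\begin{cases}(g^{-1}\omega,-)&\text{if $g^{-1}\omega$ is defined,}\\(\omega,+)&\text{otherwise.}\end{cases}$$
The bi-infinite run gives a non-recursive orbit of $f$. Finally, $\Omega\times\{\pm\}$ consists of finitely many copies of $\Z$, say $b$ of them. Identify these affinely, preserving order, with the residue classes modulo $b$ in $\Z$.
\end{proof}

Let $\mu(n)$ be the slope of $f$ at $f^{-1}(n)$. Since $f$ sends residue classes to residue classes, $\mu$ is periodic. Replacing $d$ by a multiple, we may assume that $\mu$ has period $d$. Then
\begin{equation}\label{e:slope}
f\big(f^{-1}(n)+k\big)=n+\mu(n)k\qquad\text{for all } n\in\Z \text{ and } k\in d\Z.
\end{equation}

\section{A square of $3$-manifold groups}\label{s:square}

A \emph{square} in a group $V$ is a family of subgroups $E_i$, indexed by $i\in\Z/4$, such that each $Z_i=E_i\cap E_{i+1}$ is infinite cyclic and each $E_i\cap E_{i+2}$ is trivial. We call the $E_i$ its \emph{sides}, the $Z_i$ its \emph{corners}, and the nine groups $V$, $E_i$, $Z_i$ its \emph{faces}. Intersecting with a finite-index subgroup of $V$ gives a square in that subgroup. This section proves:

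\begin{prop}\label{p:square}
There are a special hyperbolic group $V$, a square in $V$ with quasiconvex sides, and a class $\chi\in\Hom(V,\Q)$ that is fibred on every face.
\end{prop}

We begin with the results that we import. Italiano, Martelli and Migliorini \cite{IMM} construct a finite-volume hyperbolic $5$-manifold $M$, with toric cusps, that fibres over the circle. Its fundamental group has finite index in a right-angled Coxeter group, which in turn has finite index in $\mathrm O(5,1;\Z)$ \cite{RT}.

Fix disjoint horospherical neighbourhoods of the cusps. Given a finite cover $M'\to M$, delete their preimages to get a compact manifold $M'_0$. The fibration can be taken to cut each boundary torus of $M'_0$ into totally geodesic $3$-tori. Let $\widehat M$ be obtained from $M'_0$ by coning off these $3$-tori fibrewise.

\begin{thm}[Fujiwara--Manning \cite{FM}; Italiano--Martelli--Migliorini \cite{IMM}]\label{t:fill}
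Suppose that the boundary tori of $M'_0$ have systole greater than $2\pi$. Then the hyperbolic metric on $M'_0$ extends to a locally $\CAT(\kappa)$ metric on $\widehat M$, for some $\kappa<0$. Moreover, $\widehat M$ fibres over the circle, and the fibre is a finite aspherical complex.
\end{thm}

Groves and Manning \cite{GM} observed that these fillings can be chosen special. We need this with the cusp neighbourhoods prescribed, so we recall the following result of Wise \cite[Theorem~15.6]{Wise}. Suppose that a virtually special group is hyperbolic relative to abelian subgroups $P_j$. Then there are finite-index subgroups $P_j^\circ\le P_j$ such that, for any $N_j\le P_j^\circ$ with $P_j/N_j$ virtually cyclic, the quotient by the normal closure of the $N_j$ is hyperbolic and virtually special.

Apply this to $\pi_1M$, and let $M'$ be a principal congruence cover of sufficiently divisible level. Its cusp groups lie in the conjugates of the $P_j^\circ$, and its boundary systoles exceed $2\pi$. Let the $N_j$ be the fundamental groups of the coned-off $3$-tori. Then $\pi_1\widehat M$ has finite index in the resulting quotient, so it is virtually special.

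Next we locate a square. Let $q$ be the form $x_1^2+\dots+x_5^2-x_6^2$.

\begin{lemma}\label{l:planes}
There are rational planes $\Pi_i<\R^6$, for $i\in\Z/4$, with the following properties, where $W_i=\Pi_{i-1}+\Pi_i$.
\begin{enumerate}
\item Each $\Pi_i$ has signature $(1,1)$, any three of them span $\R^6$, and $q$ is positive definite on each $W_i\cap W_{i+2}$.
\item Each $W_i$ is $4$-dimensional and anisotropic over $\Q_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard these as conditions on eight spanning vectors. Then (1) is open over $\R$ and (2) is open over $\Q_2$. As $\Q$ is dense in $\R\times\Q_2$, it suffices to satisfy them separately.

For (1), write $\R^{5,1}=\R^{2,1}\oplus\R^3$. Let $a_1,\dots,a_4\in\R^{2,1}$ be the vectors $(\pm\frac12,\pm\frac12,1)$ in cyclic order. Choose $b_1,\dots,b_4\in\R^3$ so that any three are independent, and let $\Pi_i$ be spanned by $a_i$ and $b_i$. Then $W_i\cap W_{i+2}$ is spanned by a vector of $\R^3$ and one of $(1,0,0),(0,1,0)\in\R^{2,1}$, so (1) holds.

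For (2), let $\Pi_1=\Pi_3$ be spanned by the first two basis vectors and $\Pi_2=\Pi_4$ by the next two. The sum of four squares is anisotropic over $\Q_2$.
\end{proof}

\begin{lemma}\label{l:seed}
There is a special hyperbolic group $V$ that has a fibred class and contains a square whose sides are quasiconvex closed hyperbolic $3$-manifold groups.
\end{lemma}

\begin{proof}
Each $W_i$ determines a totally geodesic $3$-space $Y_i\subset\HH^5$, and $Y_i\cap Y_{i+1}$ is the line determined by $\Pi_i$. The closures of $Y_i$ and $Y_{i+2}$ in $\HH^5\cup\partial\HH^5$ are disjoint, so these two have a common perpendicular.

Let $E_i<\pi_1M$ be the pointwise stabiliser of $W_i^\perp$. It is a torsion-free arithmetic subgroup of $\mathrm O(W_i)$. As $W_i$ is anisotropic over $\Q$, it acts cocompactly on $Y_i$. For the same reason $E_i\cap E_{i+1}$, which is the pointwise stabiliser of $\Pi_i^\perp$, acts cocompactly on $Y_i\cap Y_{i+1}$.

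The four spaces $Y_i$ and the two perpendiculars have compact image in $M$. Choose closed cusp neighbourhoods that miss this image. Choose $M'$ as above, put $V=\pi_1\widehat M$, and replace each $E_i$ by $E_i\cap\pi_1M'$. By Theorem~\ref{t:fill}, $V$ is torsion-free hyperbolic and has a fibred class.

The universal cover of $M'_0$ maps equivariantly to that of $\widehat M$, by a local isometry on its interior. This map embeds each $Y_i$ isometrically as a convex subspace $\overline Y_i$ \cite[II.4.14]{BH}. So $E_i$ embeds in $V$ as a quasiconvex subgroup.

The convex set $\overline Y_i\cap\overline Y_{i+1}$ contains a line and coincides with it in a neighbourhood of that line, so it equals the line. Hence the intersection of $E_i$ and $E_{i+1}$ in $V$ is infinite cyclic. The image of the common perpendicular still meets $\overline Y_i$ and $\overline Y_{i+2}$ at right angles. As $\kappa<0$, it is the unique shortest segment between them. The intersection of $E_i$ and $E_{i+2}$ in $V$ fixes this segment, so is trivial. Finally, pass to a special subgroup of finite index.
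\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:square}]
Start with the square of Lemma~\ref{l:seed} and a class $\chi$ that is fibred on $V$. Let $A$ be a side or a corner. We claim that there is a finite-index subgroup $A_1\le A$ such that $\chi|_{A_1}$ is a limit of fibred classes. This is clear for a corner. For a side it is Agol's theorem \cite[Theorem~5.1]{Agol}: for a closed hyperbolic $3$-manifold with virtually RFRS fundamental group, every rational class lies in the closure of a fibred cone after pulling back to some finite cover. Subgroups of special groups are virtually RFRS \cite{Agol, HW}.

Choose a finite-index subgroup $V_1\le V$ with a retraction $r:V_1\to A_1$. Let $\eta$ be a fibred class on $A_1$ close to $\chi|_{A_1}$, and put
$$\chi_1=\chi|_{V_1}+(\eta-\chi|_{A_1})\circ r.$$
Then $\chi_1$ is close to $\chi|_{V_1}$ and restricts to $\eta$ on $A_1$. By Lemma~\ref{l:open}, it is fibred on $A\cap V_1$, and also on $A'\cap V_1$ for each face $A'$ on which $\chi$ was fibred. Replace $(V,\chi)$ by $(V_1,\chi_1)$, and repeat this for each side and corner in turn.
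\end{proof}

\section{Retractions onto the sides}\label{s:retract}

Here we improve the square as follows.

\begin{prop}\label{p:retractions}
In Proposition~\ref{p:square} we may assume that there are retractions $r_i:V\to E_i$ with
$$r_i(E_{i+1})=Z_i,\qquad r_i(E_{i-1})=Z_{i-1},\qquad r_i(E_{i+2})=1.$$
\end{prop}

The proof uses a standard ping-pong argument.

\begin{lemma}\label{l:pingpong}
Let $P$ and $Q$ be quasiconvex subgroups of a special hyperbolic group $V$, with $P\cap Q=1$. After intersecting $V$, $P$ and $Q$ with any sufficiently small finite-index subgroup, the following hold.
\begin{enumerate}
\item $\<P,Q\>=P\ast Q$, and $\<P_1,Q_1\>$ is quasiconvex whenever $P_1\le P$ and $Q_1\le Q$ have finite index.
\item Every quasiconvex $U\le V$ lies in a finite-index subgroup $V_U$ such that, for all $P_1\le P\cap V_U$ and $Q_1\le Q\cap V_U$,
$$\<P_1,Q_1\>\cap U=\<P_1\cap U,\ Q_1\cap U\>.$$
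\end{enumerate}
\end{lemma}

\begin{proof}
Work in a Cayley graph of the original group. Since $P\cap Q=1$, the Gromov products of elements of $P$ with elements of $Q$ are bounded. By residual finiteness we may pass to a subgroup with no short non-trivial elements. Given an alternating product $b_1\cdots b_k$ of non-trivial elements of $P$ and $Q$, the concatenation of geodesics for the $b_j$ is then a quasigeodesic with uniform constants and distinct endpoints. This gives (1).

If the product lies in $U$, then this path stays within a distance $c$ of $U$, where $c$ is independent of the product. So $b_1\in Uy$ for some $y$ of length at most $c$. Choose $V_U\ge U$ to contain no element outside $U$ of length at most $c$. If $b_1\in V_U$, then $y\in V_U$, so $y\in U$ and $b_1\in U$. Induction on $k$ gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:retractions}]
Pass to a finite-index subgroup in which Lemma~\ref{l:pingpong} holds for both pairs of opposite sides.

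First use the pair $(E_2,E_4)$. Put $E_i^*=E_i\cap V_{E_1}\cap V_{E_3}$ for $i=2,4$, and let $B=E_2^*\ast E_4^*$. Let $z_1,z_2,z_3,z_4$ generate the infinite cyclic groups
$$E_1\cap E_2^*,\qquad E_2^*\cap E_3,\qquad E_3\cap E_4^*,\qquad E_4^*\cap E_1,$$
and put $R_i=\<z_{i-1},z_i\>\le E_i$. The lemma shows that $B$ is quasiconvex, and that
$$B\cap E_1=R_1=\<z_4\>\ast\<z_1\>,\qquad B\cap E_3=R_3=\<z_2\>\ast\<z_3\>.$$

Now use the pair $(E_1,E_3)$. Put $E_i^*=E_i\cap V_B$ for $i=1,3$, and let $A=E_1^*\ast E_3^*$. Then $A$ is quasiconvex, and $J=A\cap B=R_1\ast R_3$ is free on $z_1,\dots,z_4$. Each $R_i$ lies in $E_i^*$. It is quasiconvex, being a free factor of the quasiconvex subgroup $J$.

Let $\ell$ be the constant of Theorem~\ref{t:amalgam} for $A$ and $B$. Choose a finite-index subgroup $V_1\ge J$ with no element outside $J$ of length less than $\ell$. For each $i$, let $D_i$ be the intersection of $E_i^*\cap V_1$ with a finite-index subgroup of $V$ that retracts onto $R_i$. Then $D_i$ has finite index in $E_i$ and retracts onto $R_i$. By Theorem~\ref{t:amalgam}, the subgroup
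$$D=\<D_1,D_2,D_3,D_4\>=(D_1\ast D_3)\ast_J(D_2\ast D_4)$$
is quasiconvex. It is obtained from the free product of the $D_i$ by identifying the two copies of each $z_i$.

We can therefore define a retraction $D\to D_i$ as follows. Kill $D_{i+2}$. Retract $D_{i+1}$ onto $R_{i+1}$ and then kill $z_{i+1}$. Retract $D_{i-1}$ onto $R_{i-1}$ and then kill $z_{i-2}$. Applying this retraction shows that $D_i\cap D_{i+1}=\<z_i\>$.

Replace $V$ by a finite-index subgroup that retracts onto $D$, and replace each $E_i$ by $D_i$. The composite retractions have the required properties. Each face has been replaced by a subgroup of finite index, so $\chi$ is still fibred on it.
\end{proof}

We fix this square and this $\chi$ for the rest of the article, and record two consequences. Let $\mathcal L$ be the graph with vertex set $\bigsqcup_iV/E_i$ and edge set $\bigsqcup_iV/Z_i$, in which $xZ_i$ joins $xE_i$ to $xE_{i+1}$.

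\begin{cor}\label{c:link}
The graph $\mathcal L$ has girth at least $4$. The fixed set in $\mathcal L$ of a non-trivial element $g\in V$ is empty, a vertex, or a closed edge.
\end{cor}

\begin{proof}
The graph is bipartite, by the parity of $i$. It has no multiple edges, because $E_i\cap E_{i+1}=Z_i$.

By Lemma~\ref{l:retract}, $g$ fixes at most one vertex of each type $i$. It cannot fix vertices of both types $i$ and $i+2$, because $r_i$ is injective on conjugates of $E_i$ and kills conjugates of $E_{i+2}$. So $g$ fixes at most two vertices. If it fixes two, we may assume that they are $E_i$ and $xE_{i+1}$. Then $g=r_i(g)\in r_i(x)Z_ir_i(x)^{-1}$, so $g$ fixes the edge $r_i(x)Z_i$. This edge must join the two fixed vertices.
\end{proof}

\begin{cor}\label{c:unity}
There are classes $\xi_1,\dots,\xi_4\in\Hom(V,\Q)$ with sum $\chi$ such that $\xi_i$ vanishes on every face that does not contain $Z_i$. Moreover, there is $\varepsilon>0$ such that $\sum_iw_i\xi_i$ is fibred on every face whenever the $w_i$ are positive rationals with all ratios $w_i/w_j$ less than $1+\varepsilon$.
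\end{cor}

\begin{proof}
The map $r_i\circ r_{i+1}$ retracts $V$ onto $Z_i$. It kills $E_{i+2}$ and $E_{i+3}$, and hence the other three corners. Put $\alpha_i=\chi\circ r_i\circ r_{i+1}$. Then $\chi'=\chi-\sum_i\alpha_i$ vanishes on every corner.

So $\beta_i=\chi'\circ r_i$ agrees with $\chi'$ on $E_i$ and vanishes on the other sides, and $\gamma=\chi'-\sum_i\beta_i$ vanishes on every side. Take $\xi_1=\alpha_1+\beta_1+\gamma$, and $\xi_i=\al_i+\beta_i$ for $i\neq1$.

For the last assertion, divide by $w_1$ and apply Lemma~\ref{l:open}.
\end{proof}

\section{The structure of $G$}\label{s:G}

\subsection*{The base}
We adapt a square complex of Lodha \cite[Section~3]{Lodha}. Take four copies $A_+,A_-,B_+,B_-$ of $\Z/11$. Join $i\in A_s$ to $j\in B_t$ when $j-i\in\Delta_{st}$, where
$$\Delta_{++}=\Delta_{--}=\{0,1\},\qquad\Delta_{+-}=\{3,5\},\qquad\Delta_{-+}=\{0,2\}.$$
This bipartite graph has no $4$-cycles, and each $A_s\cup B_t$ spans a cycle \cite{Lodha}. Delete one edge from each of these four cycles, and call the result $\Lambda$.

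Let $\Theta_A$ be the graph with vertices $0$ and $1$, with an edge from $0$ to $1$ for each element of $A_+$, and with an edge from $1$ to $0$ for each element of $A_-$. Define $\Theta_B$ likewise. Let $K_0\subset\Theta_A\times\Theta_B$ be the union of the squares $a\times b$ for which $a$ and $b$ are adjacent in $\Lambda$. It contains the whole $1$-skeleton, and each of its vertex links is $\Lambda$, which has girth at least $6$.

The universal cover $\widetilde K$ has a height function $\theta$ that is integral on vertices and increases by $1$ along each directed edge. It defines a homomorphism $\theta_*:\pi_1K_0\to\Z$ with image $2\Z$. All ascending and descending links are paths. By Bestvina--Brady Morse theory \cite{BB}, the level sets of $\theta$ are trees, so $N=\ker\theta_*$ is a finitely generated free group. It is non-trivial because $K_0$ retracts onto $\Theta_A$.

Let $L>4$ be an even integer, to be specified in Section~\ref{s:action}. Put
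$$C=\theta_*^{-1}(L\Z),\qquad K=C\backslash\widetilde K,\qquad t=\theta_*/L:C\to\Z.$$
Then $t$ is onto and has kernel $N$.

\subsection*{The complex of groups}
Collapsing each of $\Theta_A$ and $\Theta_B$ onto a single edge folds $K$ and $\widetilde K$ onto a square. Label this square by $V$, its sides cyclically by the $E_i$, and its corners by the $Z_i$. Each cell $\sigma$ of $K$ or $\widetilde K$ then receives a copy $V_\sigma$ of a face, with $V_\tau\le V_\sigma$ when $\tau\subset\sigma$.

This is a simple complex of groups, and we let $G$ be its fundamental group over $K$. Explicitly,
$$G=\widetilde G\rtimes C,$$
where $\widetilde G$ is the direct limit of the $V_\sigma$ over the cells of $\widetilde K$, and $c\in C$ conjugates $V_\sigma$ to $V_{c\sigma}$ by the identity map of the face.

\begin{prop}\label{p:G}
The group $G$ acts cocompactly on a $\CAT(-1)$ complex $X$ whose cell stabilisers are the conjugates of the $V_\sigma$. It is torsion-free and hyperbolic, and $C$ is malnormal and quasiconvex in $G$.
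\end{prop}

We use Martin's combination theorem \cite{Martin}, which concerns a non-positively curved, strictly developable, simple complex of groups over a finite piecewise hyperbolic complex. Suppose that the local groups are hyperbolic, the local maps are quasiconvex embeddings, and the universal cover is hyperbolic. Suppose also that subsets of the universal cover with infinite pointwise stabiliser have uniformly bounded diameter. Then the fundamental group is hyperbolic.

\begin{proof}
Cut each square of $K$ into four \emph{quarters}. The vertices of a quarter are an \emph{old vertex}, two \emph{midpoints} and a \emph{centre}. The local group at the centre of a square $\sigma$ is $V_\sigma$. At the midpoint of an edge $\tau$, and along the segments from there to the adjacent centres, it is $V_\tau$. On the rest of the star of an old vertex $v$ it is $V_v$.

Metrise each quarter as the symmetric hyperbolic quadrilateral with angle $\pi/3$ at the old vertex and right angles elsewhere. In the local developments, the link of an old vertex is $\Lambda$, that of a midpoint is a complete bipartite graph, and that of a centre is $\mathcal L$. So every embedded circuit in a link has length at least $2\pi$. By \cite[II.12.28]{BH}, the $V_\sigma$ embed in $\widetilde G$ and the development $X$ over $\widetilde K$ is $\CAT(-1)$. The group $G$ acts on $X$ with quotient $K$, and the stabiliser of a cell fixes it pointwise. An element of finite order fixes a point, so $G$ is torsion-free.

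We claim that the fixed set $\Phi$ of an element $g\neq1$ lies in the closed star of a vertex. If non-empty, it is a connected subcomplex.

Suppose that $\Phi$ contains an old vertex $v$. Then it contains the closed star $\Sigma$ of $v$. By Corollary~\ref{c:link}, $\Phi$ coincides with $\Sigma$ near each centre in $\Sigma$. At a midpoint $m\in\Sigma$, all the edges leading to centres lie in $\Sigma$. If $\Phi$ contained a cell at $m$ outside $\Sigma$, then it would contain an edge from $m$ to a second old vertex. It would then contain a second quarter at each centre adjacent to $m$, which we have just excluded. So $\Phi=\Sigma$.

Suppose instead that $\Phi$ contains no old vertex. Then it is a graph whose edges join midpoints to centres, and by Corollary~\ref{c:link} each centre has valence at most one in $\Phi$. This proves the claim.

Our complex of groups is strictly developable, since the folding gives a morphism to $V$ that is injective on local groups. So Martin's theorem shows that $G$ is hyperbolic. Finally, $C$ is a retract of $G$, so Lemma~\ref{l:retract} applies.
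\end{proof}

\section{The action of $G$ on $\Z$}\label{s:action}

Let $f$, $d$, $\mu$ and $n_0$ be as in Section~\ref{s:perm}.

\begin{prop}\label{p:action}
If $L$ is sufficiently large, then $G$ acts on $\Z$ by computable permutations in such a way that:
\begin{enumerate}
\item each $c\in C$ acts as $f^{t(c)}$;
\item each $V_\sigma$ has finitely many orbits, and its point stabilisers are of type $\F_\infty$;
\item some $V_\sigma$ acts as a non-trivial group of translations.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\lambda_j=0$ for $j\le4$, put $\lambda_j=1$ for $j\ge L$, and interpolate linearly in between. For a positive integer $m$, define weights
$$w_j(n)=m\big(1+\lambda_j(\mu(n)-1)\big).$$
These are positive rationals, they take finitely many values, and they have period $d$ in $n$. First choose $L$ so large that $w_j(n)/w_k(n)<1+\varepsilon$ whenever $|j-k|\le2$, where $\varepsilon$ comes from Corollary~\ref{c:unity}. Then choose $m$ so that $w_j(n)\,\xi_i(V)\subset d\Z$ for all $i$, $j$ and $n$.

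The vertices of a square $\sigma$ of $\widetilde K$ have heights $j,j+1,j+1,j+2$ for some $j$, which we call the \emph{level} of $\sigma$. Let $v_i$ be the vertex of $\sigma$ labelled $Z_i$. When the level lies in $[0,L+2]$, define
\begin{equation}\label{e:action}
\chi_\sigma^n=\sum_{i=1}^4w_{\theta(v_i)}(n)\,\xi_i,\qquad\qquad\rho_\sigma(x)(n)=n+\chi_\sigma^n(x)\quad(x\in V).
\end{equation}
The homomorphism $\chi^n_\sigma$ takes values in $d\Z$ and depends only on $n$ modulo $d$. So $\rho_\sigma$ is an action of $V$ on $\Z$.

At levels in $[0,2]$ we have $\rho_\sigma(x)(n)=n+m\chi(x)$. At levels in $[L,L+2]$ we have $\rho_\sigma(x)(n)=n+\mu(n)m\chi(x)$. By \eqref{e:slope}, the second action is the conjugate of the first by $f$. So \eqref{e:action} extends uniquely to all squares subject to
\begin{equation}\label{e:equivariant}
\rho_{c\sigma}(x)=f^{t(c)}\rho_\sigma(x)f^{-t(c)}\qquad(c\in C,\ x\in V).
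\end{equation}

Suppose that two squares $\sigma$ and $\sigma'$ share a cell $\tau$. Translate them by an element of $C$ so that both levels lie in $[0,L+2]$. By Corollary~\ref{c:unity}, the only terms of \eqref{e:action} that can be non-zero on $V_\tau$ are those with $v_i\in\tau$. So $\rho_\sigma$ and $\rho_{\sigma'}$ agree on $V_\tau$. Hence the $\rho_\sigma$ define an action of $\widetilde G$. By \eqref{e:equivariant}, it extends to an action of $G$ that satisfies (1).

A square of level $0$ gives (3). For (2), it suffices by \eqref{e:equivariant} to consider a cell $\tau$ of a square $\sigma$ to which \eqref{e:action} applies. Our choice of $L$ makes $\chi^n_\sigma$ fibred on $V_\tau$ for every $n$. In particular it is non-zero, so $V_\tau$ has finitely many orbits on each residue class modulo $d$. The stabiliser of $n$ in $V_\tau$ is the kernel of this fibred class.
\end{proof}

Fix such an action, and let $S$ be the stabiliser of $n_0$ in $G$.

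\begin{cor}\label{c:S}
The group $S$ is of type $\F_\infty$. It contains every $G$-conjugate of $N$, and $S\cap C=N$. If $g\in G$ and $g\cdot n=n_0$, then $g\in SC$ if and only if $n\in\mathcal O$.
\end{cor}

\begin{proof}
Consider a cell of $X$ with stabiliser $V_\sigma$. The $S$-orbits within its $G$-orbit correspond to the double cosets $S\backslash G/V_\sigma$, and hence to the $V_\sigma$-orbits in $G\cdot n_0$. So $S$ has finitely many orbits of cells in $X$. The cell stabiliser $S\cap gV_\sigma g^{-1}$ is conjugate to the stabiliser of $g^{-1}\cdot n_0$ in $V_\sigma$. Thus (F1) applies.

The group $N$ acts trivially on $\Z$, so its conjugates lie in $S$. The orbit $C\cdot n_0=\mathcal O$ is infinite, so $S\cap C=\ker t=N$. Finally, $g\in SC$ if and only if $g^{-1}\cdot n_0\in C\cdot n_0$.
\end{proof}

\section{Why the conjugacy problem in $H$ is unsolvable}\label{s:conj}

Let $g\mapsto g'$ be an isomorphism from $G$ to a second copy $G'$. Identify $c$ with $c'$ for $c\in C$, and define
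$$\G=G\ast_CG',\qquad H=\<S,S'\>\le\G.$$
By Proposition~\ref{p:G}, $\G$ is torsion-free and hyperbolic. It retracts onto $C$, so $C$ is malnormal in $\G$.

Because $S\cap C=S'\cap C=N$, reduced words in $S\ast_NS'$ are reduced in $\G$. So $H=S\ast_NS'$. Applying (F1) to the Bass--Serre tree, and then (F2), shows that $H$ is of type $\F$.

The centraliser in $\G$ of a non-trivial element of $N$ is a cyclic subgroup of $C$. It lies in $N$ because $C/N\cong\Z$. So we may fix $u\in N$ that generates its own centraliser in $\G$. For $g\in\G$, write $u_g=gug^{-1}$. By Corollary~\ref{c:S}, both $u_g$ and $u_{g'}$ lie in $H$ for all $g\in G$.

The next lemma plays the part that Mihailova's lemma plays for the fibre products of \cite{BR}.

\begin{lemma}\label{l:test}
For $g\in G$, the following are equivalent.
\begin{enumerate}
\item $g\in SC$.
\item $g'g^{-1}\in H$.
\item $u_g$ and $u_{g'}$ are conjugate in $H$.
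\end{enumerate}
\end{lemma}

\begin{proof}
If $g=sc$, then $g'g^{-1}=s's^{-1}$, so (1) implies (2). The elements of $\G$ that conjugate $u_g$ to $u_{g'}$ are those of the form $g'u^kg^{-1}$, so (2) implies (3).

Assume (3), so that some $g'u^kg^{-1}$ lies in $H$. We may suppose that $g\notin C$. This element then has reduced length two in $\G$. So it equals $s_1's_2$ for some $s_1,s_2\in S\ssm N$. Comparing the two reduced forms gives $g'\in s_1'C$, whence $g\in SC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that the conjugacy problem in $H$ is solvable. We show how to decide whether a given integer $n$ lies in $\mathcal O$.

By Proposition~\ref{p:action}(3), $G\cdot n_0$ is a union of residue classes for a fixed modulus, so we can decide whether it contains $n$. If it does not, then $n\notin\mathcal O$. If it does, search through $G$ for an element $g$ with $g\cdot n=n_0$. Using the solution to the word problem in $\G$, search for words in the generators of $H$ that represent $u_g$ and $u_{g'}$. By Lemma~\ref{l:test} and Corollary~\ref{c:S}, these words are conjugate in $H$ if and only if $n\in\mathcal O$. This contradicts Proposition~\ref{p:perm}.

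As $H$ has solvable word problem, it follows that $\CL_H$ has no recursive upper bound.
\end{proof}

\section{The isomorphism problem}\label{s:iso}

To pass from conjugacy to isomorphism we attach rigid groups along the test elements; compare \cite{BBMS, Bridson}. Let $T$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is hyperbolic and has Kazhdan's property (T). Let $z$ generate a maximal cyclic subgroup of $T$. Take two copies $(T_1,z_1)$ and $(T_2,z_2)$, and form the tree of groups
$$\G^+=T_1\ast_{z_1=u}\G\ast_{u=z_2}T_2.$$
This group is torsion-free and hyperbolic. For $g,h\in G\cup G'$, put
$$H(g,h)=\<gT_1g^{-1},\,H,\,hT_2h^{-1}\>\le\G^+.$$
By the normal form theorem for graphs of groups,
\begin{equation}\label{e:tree}
H(g,h)\cong T_1\ast_{z_1=u_g}H\ast_{u_h=z_2}T_2.
\end{equation}
So $H(g,h)$ is of type $\F$, and we can compute a finite presentation for it from $g$ and $h$.

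\begin{lemma}\label{l:iso}
$H(g,h)\cong H(g,g)$ if and only if $u_g$ and $u_h$ are conjugate in $H$.
\end{lemma}

\begin{proof}
Sufficiency is clear from \eqref{e:tree}.

For necessity, recall that a group with property (T) fixes a point whenever it acts on a finite-dimensional $\CAT(0)$ cube complex \cite{NR}. Apply this in turn to the Bass--Serre tree of $\G$, to $X$ with its quarters made Euclidean squares, and to a cube complex on which $V$ acts freely. This shows that $\G$ has no non-trivial subgroup with property (T).

So in the Bass--Serre tree of \eqref{e:tree}, the stabilisers of the $T_1$- and $T_2$-vertices are precisely the maximal subgroups with property (T). In $H(g,g)$, two distinct such subgroups intersect non-trivially. If the same is true in $H(g,h)$, then a non-trivial element fixes two distinct edges at the vertex stabilised by $H$. As $\<u\>$ is malnormal in $\G$, these edges lie in different orbits. So $k\<u_g\>k^{-1}\cap\<u_h\>\neq1$ for some $k\in H$. Malnormality now gives $h^{-1}kg\in\<u\>$, whence $ku_gk^{-1}=u_h$.
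\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
By Lemma~\ref{l:iso}, such an algorithm, applied to $H(g,g')$ and $H(g,g)$ for $g\in G$, would decide whether $u_g$ and $u_{g'}$ are conjugate in $H$. The proof of Theorem~\ref{t:main} shows that this is impossible.
\end{proof}

\begin{remark}
Lemma~\ref{l:test} also shows that the membership problem for $H$ in $\G$ is unsolvable. So the distortion of $H$ has no recursive upper bound.
\end{remark}

\begin{remark}
The action on $X$ shows that $\G$ has cohomological dimension at most $5$. We do not know whether Theorem~\ref{t:main} holds with $\G$ of dimension $3$ or $4$. Our argument would give this from a version of Proposition~\ref{p:square} in which $V$ has that dimension and the sides have smaller dimension.
\end{remark}

\end{document}
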